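\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hE}{\hat{\mathbb{E}}}
\newcommand{\hP}{\hat{\mathbb{P}}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\CP}{CP}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title{Universality of the maximum of the four-dimensional\\ membrane model}
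\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the four-dimensional membrane model with a non-quadratic potential. For a large class of even potentials, convex or not and at any temperature, we prove that the centred maximum converges in distribution. Up to a scale factor and a translation, the limit is the one found by Schweiger in the Gaussian case. We also prove that the extremal process converges, jointly with the field, to a Poisson cluster process driven by critical Gaussian multiplicative chaos. The proof compares the Laplacian of the field with independent noise, and then derives a differential equation for the Laplace functional of the extremal process.
\end{abstract}

\section{Introduction}
\subsection{The membrane model}
Let $\Lambda_N=[0,N]^4\cap\Z^4$ and $\Delta_1\psi_v=\sum_{w\sim v}(\psi_w-\psi_v)$. The membrane model with potential $V$ is the probability measure
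\[
\PP^V_N(\mathrm d\psi)=\frac1{Z^V_N}\exp\Big(-\sum_{v\in\Z^4}V(\Delta_1\psi_v)\Big)\prod_{v\in\Lambda_N}\mathrm d\psi_v\prod_{v\notin\Lambda_N}\delta_0(\mathrm d\psi_v)\,.
\]
It describes an interface that resists bending, and four is its critical dimension. We are interested in $M_N=\max_{v\in\Lambda_N}\psi_v$.

For $V(s)=s^2/2$ the field is Gaussian. In that case Kurt \cite{Kur09} found the leading order of $M_N$, and Schweiger \cite{Sch20} proved that $M_N-\frac1\pi\log N+\frac3{16\pi}\log\log N$ converges in law. The non-Gaussian model was studied by Thoma \cite{Tho23}, who showed that macroscopic averages of the field are asymptotically Gaussian when $V$ is even and uniformly convex with bounded second and third derivatives. In dimension four such averages do not determine the maximum. To our knowledge, not even the leading order of $M_N$ was known for any non-quadratic $V$.

Throughout we assume that $V\in C^2(\R)$ is even, that $V(0)=0$, and that for some $c_V,C_V>0$
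\begin{equation}\label{e:V}
V'(s)\ge c_Vs\quad\text{and}\quad V''(s)\le C_Ve^{C_Vs}\qquad\text{for all }s\ge0\,.
\end{equation}
The first condition is the one used for gradient models in \cite{BCS26}; see also \cite{Sel24}. The class \eqref{e:V} is invariant under changes of temperature. It contains Thoma's potentials, as well as $s^2+s^4$, $\cosh s-1$ and non-convex functions such as $s^2/8+1-\cos s$. We set
\[\sigma^2=\int s^2e^{-V(s)}\ud s\Big/\int e^{-V(s)}\ud s\,.\]

\begin{theorem}\label{t:max}
Assume \eqref{e:V}. There is a constant $a_V\in(0,\infty)$ such that for all $x\in\R$
\[
\lim_{N\to\infty}\PP^V_N\Big(\frac{M_N}{\sigma}-\frac1\pi\log N+\frac3{16\pi}\log\log N\le x\Big)=\E\exp\big(-a_V\mathcal Ze^{-8\pi x}\big)\,.
\]
The random variable $\mathcal Z\in(0,\infty)$ does not depend on $V$. It is the total mass of the measure $\M_\Phi$ defined in \eqref{e:chaos} below. In particular, the limit law is a translate of the one in the Gaussian model.
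\end{theorem}

\subsection{Log-correlated fields}
The extremes of log-correlated fields are expected to be universal. This is well understood for branching processes \cite{Bra83,Aid13,Mad17}. For the two-dimensional Gaussian free field the maximum converges \cite{BDZ16}, and so does the full extremal process, with an intensity given by critical chaos \cite{BL18,BL20}. Ding, Roy and Zeitouni \cite{DRZ17} gave a criterion for convergence of the maximum of a general Gaussian field, and \cite{Sch20} verifies it. Ge, Li and Zhao \cite{GLZ25} then showed that the local maxima of the Gaussian membrane model converge to a Poisson process with a random intensity.

Non-Gaussian fields without a tree structure are much harder, because Gaussian comparison inequalities are not available. Convergence of the maximum is known in some cases, such as the sine-Gordon field \cite{BH22} and the circular $\beta$-ensemble \cite{PZ25}. For the Ginzburg--Landau model, which is the gradient analogue of $\PP^V_N$, the leading order was found in \cite{BW20} and tightness was proved in \cite{SWZ24}.

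Our second theorem describes all the high points under $\PP^V_N$. Let
\[
\lambda=\sqrt8\pi\,,\qquad\gamma=\sqrt8\,,\qquad m_N=\gamma\log N-\frac3{2\gamma}\log\log N\,,\qquad\varphi_N=\frac\lambda\sigma\psi\,.
\]
Let $G$ be the Green's function of $\Delta^2$ on $(0,1)^4$ with Dirichlet boundary data, and let $\Phi$ be the centred Gaussian field with covariance $\lambda^2G$. Fix a smooth radial mollifier $\vartheta\ge0$ supported in the unit ball. The critical chaos of $\Phi$ is the limit in probability
\begin{equation}\label{e:chaos}
\M_\Phi(\mathrm dx)=\lim_{\eps\to0}\sqrt{\log(1/\eps)}\,\eps^4e^{\gamma\,\Phi*\vartheta_\eps(x)}\ud x\,.
\end{equation}
We use the same notation for other fields.

A \emph{cluster law} is a probability measure $\mathcal D$ on locally finite point configurations in $(-\infty,0]$ that contain $0$. Given a measure $\mu$, we write $\CP(\mu,\mathcal D)$ for the law of $\sum_i\sum_{s\in\mathcal C_i}\delta_{(x_i,t_i+s)}$. Here $(x_i,t_i)$ are the points of a Poisson process with intensity $\mu(\mathrm dx)\gamma e^{-\gamma t}\ud t$, and the $\mathcal C_i$ are independent samples of $\mathcal D$.

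\begin{theorem}\label{t:ext}
Assume \eqref{e:V}. There are $a_V\in(0,\infty)$ and a cluster law $\mathcal D_V$ such that
\[
\Big(\varphi_N,\ \sum_{v\in\Lambda_N}\delta_{(v/N,\,\varphi_{N,v}-m_N)}\Big)\longrightarrow(\Phi,\Xi)\qquad\text{in law,}
\]
where, conditionally on $\Phi$, the process $\Xi$ has law $\CP(a_V\M_\Phi,\mathcal D_V)$.
\end{theorem}

For the field we mean convergence of finitely many of the averages $\varphi_N(f)=N^{-4}\sum_vf(v/N)\varphi_{N,v}$, $f\in C_c^\infty((0,1)^4)$. For the point process we use the vague topology on $(0,1)^4\times\R$.

\begin{remark}
Near a high point the law of $\Delta_1\psi$ is tilted by an amount of order one, so the field there is not approximately Gaussian. The theorem says that this affects only $a_V$ and $\mathcal D_V$. We construct both as limits and have no closed formula for them. Potentials that are flat at the origin, such as $s^4$, and potentials of subquadratic growth are not covered.
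\end{remark}

\subsection{Fields driven by independent noise}
Let $g$ be the Green's function of $-\Delta_1$ on $\Z^4$, and set $\kappa=\lambda g$. By \cite[Theorem 4.3.1]{LL10},
\begin{equation}\label{e:kappa}
\kappa(y)=\bar\kappa(y)+O(|y|^{-4})\,,\qquad\bar\kappa(y):=\frac1{\sqrt2\pi|y|^2}\,.
\end{equation}
We have $\psi=g*\eta$ with $\eta=-\Delta_1\psi$. The vector $\eta$ consists of independent variables conditioned on about $N^3$ linear constraints, so we first study the problem without constraints.

Let $(\xi_y)_{y\in\Z^4}$ be independent with law $\nu$. For real $R$ define
\[
X_R(x)=\sum_{|y|\le R}\kappa(y)\xi_{x+y}\,,\qquad\Xi_R=\sum_{x\in\Z^4}\delta_{(x/R,\,X_R(x)-m_R)}\,,\qquad W_R(f)=R^{-2}\sum_yf(y/R)\xi_y\,.
\]
Let $W$ be white noise on $\R^4$, and let $\sX=(\bar\kappa\one_{|\cdot|\le1})*W$.

\begin{theorem}\label{t:iid}
Let $\nu$ have mean zero and variance one, and assume $\int e^{ts}\nu(\mathrm ds)\le e^{Ct^2}$ for all $t$. There are $a\in(0,\infty)$ and a cluster law $\mathcal D$ such that $(W_R,\Xi_R)\to(W,\Xi)$ in law as $R\to\infty$, where, conditionally on $W$, the process $\Xi$ has law $\CP(a\M_\sX,\mathcal D)$.
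\end{theorem}

Let us describe the proofs. Around each point we split the noise into concentric shells, which turns $X_R(x)$ into a random walk. This is in the spirit of the concentric decomposition of \cite{BL18}, and our barrier arguments follow the tradition of \cite{Bra83,Aid13,BDZ16}. Seen from a high point, the two ends of the walk decouple. The inner end carries all the dependence on $\nu$, and the outer end produces the chaos. The shells depend on the point, so there is no coarse field given which the high points are independent. We use the decoupling instead to derive a linear differential equation for the conditional Laplace functional of $\Xi$.

To return to $\PP^V_N$, we show that in the bulk $\eta$ has a \emph{bounded} density with respect to independent noise, and that this density asymptotically depends only on macroscopic averages. Such a density does not change the conditional law of $\Xi$ given $W$. From \cite{Sch20} we need only estimates for the Green's function.

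Section \ref{s:prelim} collects facts on random walks and critical chaos. Section \ref{s:iid} proves Theorem \ref{t:iid}, Section \ref{s:gibbs} treats the Gibbs measure, and Section \ref{s:main} completes the proofs.

\subsection{Notation}
Constants $C,c>0$ may depend on $V$ or $\nu$ and may change from line to line. Further dependence is shown by subscripts where it matters. We write $|a|$ for the Euclidean norm, $\mu(f)=\int f\ud\mu$, and $C_c^+$ for non-negative continuous functions of compact support. We fix $\alpha=\frac1{20}$.

A random variable $\Theta$ is \emph{sub-Gaussian at scale $\eps$} if $\PP(|\Theta|>t\eps)\le Ce^{-ct^2}$ for all $t>0$. We use Dudley's chaining bound in the following form. Suppose that $\E e^{\langle a,\xi\rangle}\le Ce^{C|a|^2}$ for all $a$, and that the vectors $a_x$, indexed by points of a ball of radius $s$, satisfy $|a_x|\le\eps$ and $|a_x-a_{x'}|\le\eps(|x-x'|/s)^{1/4}$. Then $\sup_x|\langle a_x,\xi\rangle|$ is sub-Gaussian at scale $\eps$.

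\section{Preliminaries}\label{s:prelim}
\subsection{Random walk estimates}
A walk $B$ with $N(0,\ell)$ steps, $\ell\in[1,2]$, started at $a\ge0$, satisfies for $b\ge0$ the standard bounds (see \cite[Section 2]{Aid13})
\begin{equation}\label{e:ballot}
\PP\big(\min_{j\le n}B_j\ge0,\ B_n\in[b,b+1]\big)\le C\frac{(1+a)(1+b)}{(1+n)^{3/2}}\,,\qquad\E\big[B_n;\min_{j\le n}B_j\ge0\big]\le C(1+a)\,.
\end{equation}

Let $\F_0,\dots,\F_{n+1}$ be independent $\sigma$-fields. We call a walk $Y_0=0,Y_1,\dots,Y_n$ \emph{admissible} if its steps $\zeta_j$ are $\F_j$-measurable, $\E\zeta_j^2\le C$, and there are $\F_j$-measurable $N(0,\ell)$ variables $\beta_j$ with $\E|\zeta_j-\beta_j|\le Ce^{-j}$. Every segment of an admissible walk is admissible. We write $\bar\jmath=\min(j,n-j)$ and $\rho(j)=\bar\jmath^{\,\alpha}$, and for $a,b\ge0$
\[
\mathcal E_{a,b}=\{a+Y_j\ge-\rho(j)\ \forall j,\ a+Y_n\in[b,b+1]\}\,,\qquad q=\frac{(1+a)(1+b)}{(1+n)^{3/2}}\,.
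\]

\begin{lemma}\label{l:walk}
Let $Y$ be admissible.
\begin{enumerate}
\item $\PP(\mathcal E_{a,b})\le Cq$.
\item $\PP\big(\mathcal E_{a,b},\ a+Y_j\le3\rho(j)\text{ for some $j$ with }\bar\jmath\ge k\big)\le Ck^{-1/4}q$.
\item If $0\le j\le n$ and $A\in\F_{j-1}\vee\F_j\vee\F_{j+1}$, then $\PP(\mathcal E_{a,b}\cap A)\le C(1+\bar\jmath)^2\,\PP(A)^{1/2}q$.
\item There is $L$ such that $\PP(Y_j\ge\rho(j)-L\ \forall j,\ |Y_n|\le L)\ge cn^{-3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $a+Y$ satisfies the first bound in \eqref{e:ballot}. Let $i$ be the last index with $|\zeta_i-\beta_i|>e^{-i/2}$, and $i=0$ if there is none. For a given $i\ge1$ this inequality has probability at most $Ce^{-i/2}$. After time $i$ the walk stays within distance $2$ of a walk with steps $\beta_j$. Conditioning on $\F_0,\dots,\F_i$, and using \eqref{e:ballot} and Cauchy--Schwarz, we obtain the bound
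\[
C\sum_{i=0}^n(1+a+i)e^{-i/4}(1+b)(1+n-i)^{-3/2}\le Cq\,.
\]

On $\mathcal E_{a,b}$, suppose that $a+Y_j\le3\rho(j)$ for some $j$, and choose such a $j$ with $\bar\jmath$ maximal. Then $a+Y$ stays above $-\rho(j)$ at all times. Applying the bound just proved before and after time $j$, we see that for a given $j$ this has probability at most
\[C(1+\rho(j))^5(1+\bar\jmath)^{-3/2}q\le C(1+\bar\jmath)^{-5/4}q\,.\]
Summing over $j$ gives (ii). It also gives (i), because the walk stays positive if there is no such $j$.

For (iii) we may assume $n\ge10$. If $j\le n/2$, condition on $\F_0,\dots,\F_{j+1}$. Since $t\mapsto t^\alpha$ is subadditive, the remaining walk satisfies an event $\mathcal E_{a',b'}$ with $a'=a+Y_{j+1}+(j+1)^\alpha$ and $b'=b+(j+1)^\alpha$. Now use (i) and Cauchy--Schwarz. If $j>n/2$, condition on $\F_{j-1},\dots,\F_{n+1}$ and argue in the same way for the first $j-2$ steps.

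For (iv) let $B_j=\beta_1+\dots+\beta_j$. By the reflection principle, $\{\min_jB_j\ge-1,\ |B_n|\le1\}$ has probability at least $cn^{-3/2}$. Remove from this event the part where $1+B_j\le3\rho(j)$ for some $\bar\jmath\ge k$, or where $|\zeta_j-\beta_j|>ke^{-j/2}$ for some $j$. By (ii) and (iii) for $B$, this part has probability at most $Ck^{-1/4}n^{-3/2}$. Fix $k$ large and take $L=3k+1$.
\end{proof}

\subsection{Critical chaos}
We use the following result of \cite{Pow18,JSW19}; see also \cite[Section 2]{Pow21} and \cite{Lac24}.

\begin{theorem}\label{t:gmc}
Let $X$ be a centred Gaussian field on an open subset of $\R^4$ whose covariance is $-\log|x-y|$ plus a smooth function, and let $X_\eps=X*\vartheta_\eps$. Then
\[
(\gamma\Var X_\eps-X_\eps)\,e^{\gamma X_\eps-4\Var X_\eps}\ud x\qquad\text{and}\qquad\sqrt{\tfrac\pi2\log(1/\eps)}\;e^{\gamma X_\eps-4\Var X_\eps}\ud x
\]
converge vaguely in probability to the same measure. Almost surely this measure has no atoms and charges every non-empty open set.
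\end{theorem}

Since $\Var X_\eps+\log\eps$ converges locally uniformly, the limit $\M_X$ in \eqref{e:chaos} exists. Moreover,
\begin{equation}\label{e:shift}
\M_{X+h}=e^{\gamma h}\M_X\qquad\text{for every random continuous function }h\,.
\end{equation}
By elliptic regularity the theorem applies to $\Phi$. It also applies to $\sX'=(\bar\kappa\chi)*W$, where $\chi$ is a smooth radial cut-off that equals $1$ near $0$ and is supported in the unit ball. As $\sX-\sX'$ is continuous, $\M_\sX$ exists as well.

We need an approximation of $\M_\sX$ that is adapted to shells. Let
\[
\sU_i(x)=\gamma i-\int_{e^{-i}<|y|\le1}\bar\kappa(y)W(x+\mathrm dy)\,,\qquad Z_k(x)=\int_{|y|\le e^{-k}}(\bar\kappa*\vartheta_{e^{-k}})(y)W(x+\mathrm dy)\,.
\]
The variance $v$ of $Z_k(x)$ does not depend on $k$. Define
\[
D_k=\sU_k^+\,e^{4k-\gamma\sU_k}\,e^{\gamma Z_k-4v}\,,\qquad D^L_k=D_k\one\{\sU_i\ge i^\alpha-L\text{ for }1\le i\le k\}\,.
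\]
Under the weight $e^{4k-\gamma\sU_k(x)}$, the sequence $(\sU_i(x))_{i\le k}$ is a standard Gaussian random walk independent of $Z_k(x)$.

\begin{lemma}\label{l:chaos}
Let $K$ be a closed cube.
\begin{enumerate}
\item $D_k\ud x\to c_0\M_\sX$ vaguely in probability, for a constant $c_0>0$.
\item $\lim_{L\to\infty}\sup_k\PP\big(\int_K(D_k-D_k^L)\ud x>\delta\big)=0$ for every $\delta>0$.
\item $\sup_k\E\big(\int_KD^L_k\ud x\big)^2<\infty$ for every $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Var(\sU_i(x)-\sU_i(x'))\le Ce^i|x-x'|$. The Borell--TIS inequality on cubes of side $e^{-i}$ therefore gives $\PP(\min_K\sU_i<-t)\le C_Ke^{-\gamma t}$. Hence the event
\[\Omega_{L_0}=\{\sU_i\ge-L_0-i^\alpha\text{ on $K$ for all }i\}\]
has probability tending to one as $L_0\to\infty$.

(i) Let $\eps=e^{-k}$ and $\mu_k=\eps^4e^{\gamma\sX'_\eps}\ud x$, so that $\sqrt k\,\mu_k$ converges. By the mean value property, $\bar\kappa*\vartheta_\eps=\bar\kappa$ outside the ball of radius $\eps$. It follows that $h_k:=\gamma k-\sU_k+Z_k-\sX'_\eps$ converges locally uniformly in probability to $\sX-\sX'$. Now $D_k\ud x=e^{\gamma h_k-4v}\,\sU_k^+\ud\mu_k$, and
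\[\sU_k^+-(\gamma\Var\sX'_\eps-\sX'_\eps)=\sU_k^-+Z_k-h_k+O(1)\,.\]
On $\Omega_{L_0}$ we have $\sU_k^-\le L_0+k^\alpha$. Also $\E\int_K|Z_k|\one_{|Z_k|>k^{1/4}}e^{\gamma h_k}\ud\mu_k\to0$. So the right-hand side tends to zero in $L^1(K,\mu_k)$, in probability. Theorem \ref{t:gmc} and \eqref{e:shift} give the claim.

(ii) On $\Omega_{L_0}$, suppose that $D_k(x)\ne D^L_k(x)$, and let $i\le k$ be the last index with $\sU_i(x)<i^\alpha$. Then $2i^\alpha\ge L-L_0$. The walk stays above $-L_0-i^\alpha$ up to time $i$ and is positive afterwards. By \eqref{e:ballot},
\[
\E[D_k(x)-D_k^L(x);\Omega_{L_0}]\le C_{L_0}\sum_{i:\,2i^\alpha\ge L-L_0}i^{4\alpha-3/2}\,,
\]
which tends to zero as $L\to\infty$.

(iii) Let $j\ge0$ be minimal with $2e^{-j}\le|x-x'|$. It suffices to prove
\[\E D^L_k(x)D^L_k(x')\le C_L(1+j\wedge k)\,e^{4(j\wedge k)-(j\wedge k)^\alpha}\,.\]
For $j\ge k$ this follows from Cauchy--Schwarz, because $\sU_k^2e^{-\gamma\sU_k}\le C_Le^{-k^\alpha}$ when $\sU_k\ge k^\alpha-L$.

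For $j<k$ let $B,B'$ be the disjoint balls of radius $e^{-j}$ around $x,x'$. Put $\sU_i'=\sU_i(x')-\sU_j(x')$ and
\[
Q_b=(b+\sU_k')\,e^{4(k-j)-\gamma\sU_k'}\,e^{\gamma Z_k(x')-4v}\,\one\{b+\sU_i'\ge0\text{ for }j\le i\le k\}\,.
\]
This depends only on $W|_{B'}$, and $\E Q_b\le C(1+b)$ by \eqref{e:ballot}. Splitting according to the integer part $a$ of $\sU_j(x')$ gives
\[D_k^L(x')\le\sum_{a\ge j^\alpha-L-1}e^{4j-\gamma a}Q_{a+L+1}\,.\]
With $\gamma_\pm=\gamma\pm\frac1{1+j}$, another use of \eqref{e:ballot} gives
\[
\E\big[D^L_k(x)\,\big|\,W|_{B^c}\big]\le C_L(1+|\sU_j(x)|)e^{4j-\gamma\sU_j(x)}\le C_L(1+j)\sum_\pm e^{4j-\gamma_\pm\sU_j(x)}\,.
\]
The last two weights have bounded expectation. By the Cameron--Martin formula they shift $W$ on $B'$ by a function bounded by $Ce^{2j}$. This moves all $\sU_i'$ and $Z_k(x')$ by at most $C$, so it turns $Q_b$ into at most $CQ_{b+C}$. Summing over $a$ completes the proof.
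\end{proof}

\section{Extremes for independent noise}\label{s:iid}
In this section $\nu$ is as in Theorem \ref{t:iid}, and $R$ is larger than a constant $R_0$.

\subsection{Decomposition into shells}
Let $n=\lfloor\log R\rfloor$, $\ell=(\log R)/n$, $r_j=e^{\ell j}$ and $\gamma_R=m_R/\log R$. The shells are
\[A_1=\{|y|\le r_1\}\,,\qquad A_j=\{r_{j-1}<|y|\le r_j\}\quad(2\le j\le n)\,,\qquad A_{n+1}=\{|y|>R\}\,.\]
Set $Y_0(x)=0$ and
\[
Y_j(x)=X_{r_j}(x)-\tfrac jnm_R\quad(1\le j\le n)\,,\qquad U_j(x)=Y_j(x)-Y_n(x)\,.
\]
Thus $Y_n(x)=X_R(x)-m_R$, and $U_j(x)$ depends only on the noise in the shells $x+A_i$ with $i>j$. We omit the argument when $x=0$. We call $x$ \emph{$L$-good} if
\[
Y_j(x)\ge\rho(j)-L\quad\text{for }j\le n/2\,,\qquad U_j(x)\ge\rho(j)-L\quad\text{for }j>n/2\,.
\]

Let $\hP$ have density proportional to $e^{\gamma_RX_R(0)}$. It is again a product measure. The function $\Gamma(t)=\log\E e^{t\xi_0}$ satisfies $\Gamma(t)=t^2/2+O(|t|^3)$ near zero. By \eqref{e:kappa},
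\[\sum_{|y|\le r}\kappa(y)^2=\log r+\mathrm{const}+O(1/r)\,,\qquad\sum_{y\in A_j}\kappa(y)^3\le Ce^{-2j}\,.\]
We record three consequences.

First, under $\hP$ the $j$th step of $Y$ has mean $O(e^{-j})$ and variance $\ell+O(e^{-j})$. By the Berry--Esseen bound in Wasserstein distance, $Y$ is admissible. Here $\F_j$ is generated by the noise in $A_j$ and by extra randomness for the coupling.

Second, the tilt of the noise in any three shells has a density that is bounded in $L^2$, and the chaining bound applies to the tilted noise in each shell.

Third, $\sum_{|y|\le R}\Gamma(\gamma_R\kappa(y))-\frac12\gamma_R^2\log R$ converges, and $m_R^2/(2\log R)=4\log R-\frac32\log\log R+o(1)$. Hence there is $c_1>0$ such that for all $F\ge0$
\begin{equation}\label{e:mto}
R^4\,\E F=(c_1+o(1))\,n^{3/2}\,\hE\big[e^{-\gamma_RY_n}F\big]\,.
\end{equation}

\subsection{Estimates for high points}
\begin{lemma}\label{l:barrier}
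For every cube $K$ and all $L\ge0$,
\[
\PP\big(U_j(x)<-L-\rho(j)\text{ for some }x\in RK,\ 0\le j\le n\big)\le C_Ke^{-2L}\,.
\]
In particular, taking $j=0$, we have $\PP(\max_{RK}X_R>m_R+L)\le C_Ke^{-2L}$.
\end{lemma}
\begin{proof}
Let $j<n$ be the largest index at which the barrier is violated somewhere in $RK$. Cover $RK\cap\Z^4$ by $C_Ke^{4\ell(n-j)}$ balls of radius $r_j$ with centres in that set, and translate one of the centres to $0$. We must bound the probability that $U_i\ge-L-\rho(i)$ for all $i>j$, while $U_j(x)<-L-\rho(j)$ for some $|x|\le r_j$. Let $E_t$ be the part of this event on which $U_{j+1}+L+\rho(j)\in[t,t+1)$, where $t\ge-1$ is an integer.

Let $\hP_j$ be the measure in which only the shells $i>j+1$ are tilted. Then
\[
\mathrm d\PP/\mathrm d\hP_j\le C\exp\big(-\tfrac12\gamma_R^2\ell(n-j)+\gamma_RU_{j+1}\big)\,.
\]
For $i\ge j+2$ let $\Theta_i$ be the maximum over $|x|\le r_j$ of the absolute contribution of $A_i$ to $U_{j+1}-U_j(x)$. Define $\Theta_{j+1}$ in the same way, using all shells up to $j+1$ together. The coefficient vectors for $x$ and $x'$ differ by at most $C(|x-x'|/r_i)^{1/2}$ on the $i$th of these sets. They are bounded for $i=j+1$, and vanish at $x=0$ for $i\ge j+2$. So $\Theta_i$ is sub-Gaussian at scale $Ce^{-(i-j)/2}$.

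On $E_t$ we have $\sum_i\Theta_i>t$. If $t\ge1$, then $\Theta_i>cte^{-(i-j)/4}$ for some $i$. Moreover, on $E_t$ the segment of $Y$ after time $j+1$ satisfies $\mathcal E_{a,b}$ with $a=t+2$ and $b=L+\rho(j)+1$. Lemma \ref{l:walk}(i) and (iii) give
\[
\hP_j(E_t)\le C(t+2)e^{-ct^2}(1+L+\rho(j))(n-j)^{-3/2}\,.
\]
Finally, $4-\frac12\gamma_R^2\le\frac32\frac{\log\log R}{\log R}$. Since $(\log s)/s$ decreases for $s\ge e$, this implies $e^{(4-\gamma_R^2/2)\ell(n-j)}\le C(n-j)^{3/2}$. Summing over $t$, the balls and $j$, we obtain the bound
\[C_K\sum_j(1+L+\rho(j))e^{-\gamma_R(L+\rho(j))}\le C_Ke^{-2L}\,.\qedhere\]
\end{proof}

Fix a cube $K$ and $u\ge1$. Let $\HH=\{x\in RK\cap\Z^4:|Y_n(x)|\le u\}$, and let $\HH^L$ be the set of its $L$-good points.

\begin{lemma}\label{l:high}
The following statements hold.
\begin{enumerate}
\item $\lim_{L\to\infty}\limsup_{R\to\infty}\PP(\HH\ne\HH^L)=0$.
\item For each $L$ the variables $\#\HH^L$ are uniformly integrable.
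\item For each $L$,
\[\lim_{r\to\infty}\limsup_{R\to\infty}\E\,\#\{x\in\HH^L:\ r<|x-x'|\le2R/r\text{ for some }x'\in\HH\}=0\,.\]
\item If $u$ is large, then $\liminf_{R\to\infty}\PP(\HH\neq\emptyset)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that the barrier of Lemma \ref{l:barrier} holds with $L_0$, and put $a=L_0+u$. Each $x\in\HH$ satisfies $a+Y_j(x)\ge-\rho(j)$ for all $j$. If $x$ is not $L$-good and $L\ge L_0+2u$, then $a+Y_j(x)\le3\rho(j)$ for some $j$ with $2\rho(j)\ge L-L_0-2u$. By \eqref{e:mto} and Lemma \ref{l:walk}(ii), the expected number of such points tends to zero as $L\to\infty$. Now let $L_0\to\infty$.

(ii), (iii) Let $N_{L,r}$ be the count in (iii) with $x'$ restricted to $\HH^L$. We claim that $\E N_{L,r}\to0$ as $r\to\infty$, uniformly in $R$. Translate $x$ to $0$ and suppose that $x'\in A_j$, so that $\bar\jmath\ge c\log r$. Since $x'\in\HH^L$ and $\frac{j-2}nm_R\ge m_{r_{j-2}}$, the event
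\[
E_j=\Big\{\max_{x'\in A_j}X_{r_{j-2}}(x')\ge m_{r_{j-2}}+\rho(j-2)-L-u\Big\}
\]
occurs. It depends only on the shells $j-1$, $j$ and $j+1$. Lemma \ref{l:barrier}, applied with $r_{j-2}$ in place of $R$, gives $\PP(E_j)\le C_{L,u}e^{-2\rho(j)}$. Hence $\hP(E_j)\le C_{L,u}e^{-\rho(j)}$. By \eqref{e:mto} and Lemma \ref{l:walk}(iii),
\[
\E N_{L,r}\le C_{K,L,u}\sum_{j:\,\bar\jmath\ge c\log r}(1+\bar\jmath)^2e^{-\rho(j)/2}\,,
\]
which proves the claim.

In a cube of diameter $R/r$, the points of $\HH^L$ not counted by $N_{L,r}$ are within distance $r$ of each other. So $\#\HH^L\le C_Kr^8+N_{L,r}$, which gives (ii). For $L'\ge L$, the count in (iii) is at most $N_{L',r}+\#\HH^L\one\{\HH\ne\HH^{L'}\}$. So (iii) follows from the claim, (i) and (ii).

(iv) By \eqref{e:mto} and Lemma \ref{l:walk}(iv), $\liminf\E\#\HH^L>0$ when $u$ and $L$ are large. Now use (ii).
\end{proof}

\subsection{Decoupling the two ends of the walk}
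Let
\[I_k=\{Y_j\ge j^\alpha-L\text{ for }1\le j\le k\}\,,\qquad J_k=\{U_{n-j}\ge j^\alpha-L\text{ for }1\le j\le k\}\,.\]

\begin{lemma}\label{l:factor}
Fix $L$ and $u$. Let $F(t)\in[0,1]$ be a function of $t\in\R$ and of the noise in $A_1\cup\dots\cup A_k$. Assume that it vanishes for $|t|>u$ and has a fixed modulus of continuity in $t$. Let $H\in[0,1]$ be a function of the noise in the shells $A_j$ with $j>n-k$. Then
\[
n^{3/2}\,\hE\big[F(Y_n)H;\ 0\text{ is $L$-good}\big]=\sqrt{\frac2\pi}\int\hE[F(t)Y_k;I_k]\ud t\ \,\hE[HU_{n-k};J_k]+o(1)\,,
\]
where $o(1)\to0$ as $R\to\infty$ and then $k\to\infty$, uniformly in $F$ and $H$.
\end{lemma}
\begin{proof}
Let $\tilde Y$ be obtained from $Y$ by replacing $\zeta_j$ with $\beta_j$ for $k<j\le n-k$. It is admissible. Adding an independent Brownian bridge to each $\F_j$, we interpolate $\tilde Y$ on $[k,n-k]$ by a Brownian motion. Define
\begin{align*}
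\mathcal G&=\{0\text{ is $L$-good},\ |Y_n|\le u+1\}\,,\\
\tilde{\mathcal G}&=I_k\cap J_k\cap\{\tilde Y>0\text{ on }[k,n-k],\ |\tilde Y_n|\le u+1\}\,.
\end{align*}
Each of these events is covered by boundedly many events $\mathcal E_{a,b}$ with $a=L+u+1$ and $b$ bounded, for $Y$ and $\tilde Y$ respectively.

For $k<j\le n-k$, consider the event that $|\zeta_j-\beta_j|>e^{-j/2}$ or that the oscillation of $\tilde Y$ on $[j-1,j]$ exceeds $\rho(j)/4$. By Lemma \ref{l:walk}(iii), the union of these events meets $\mathcal G\cup\tilde{\mathcal G}$ in a set of probability $o(n^{-3/2})$. By Lemma \ref{l:walk}(ii), we may also discard the part of $\tilde{\mathcal G}$ where $a+\tilde Y_j\le3\rho(j)$ for some $\bar\jmath\ge k$.

On what remains, $\max_j|Y_j-\tilde Y_j|\le Ce^{-k/2}$. If $k$ is large, $\mathcal G$ then forces $\tilde Y>0$ on $[k,n-k]$, and $\tilde{\mathcal G}$ forces $0$ to be $L$-good. So the left-hand side in the lemma equals $n^{3/2}\hE[F(\tilde Y_n)H;\tilde{\mathcal G}]+o(1)$.

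Now condition on the shells $j\le k$ and $j>n-k$. Put $a'=Y_k$, $b'=U_{n-k}$ and $\tau=\ell(n-2k)$. On $I_k\cap J_k$ we have $a',b'\ge k^\alpha-L>u$. By the reflection principle, the density of $\tilde Y_n=\tilde Y_{n-k}-b'$ at $t$, on the event that $\tilde Y>0$ on $[k,n-k]$, is
\[
\frac{e^{-(a'-b'-t)^2/2\tau}-e^{-(a'+b'+t)^2/2\tau}}{\sqrt{2\pi\tau}}\,.
\]
This is at most $\sqrt{2/\pi}\,a'(b'+t)\tau^{-3/2}$, and is asymptotic to that bound as $R\to\infty$. For fixed $k$, the variables $a'$ and $b'$ are independent and have bounded exponential moments. Finally $b'+t=b'(1+O(k^{-\alpha}))$. This relative error contributes $o(1)$, because the left-hand side is bounded by Lemma \ref{l:walk}(i).
\end{proof}

\subsection{Convergence of the extremal process}
\begin{proof}[Proof of Theorem \ref{t:iid}]
\emph{Step 1: The microscopic factor.}\\
For $z\in\Z^4$ let
\[\omega^k_z(x)=\sum_{|y|\le r_k}(\kappa(y-z)-\kappa(y))\xi_{x+y}\,.\]
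For fixed $k$ and $R\to\infty$, the $\hP$-law of $(Y_1,\dots,Y_k,\omega^k)$ converges, because $\gamma_R\to\gamma$ and $r_j\downarrow e^j$. From now on $L$ runs through a sequence tending to infinity that avoids the atoms of the limit laws of all $j^\alpha-Y_j$. Let $\mathbf n_{L,k}$ be the limit of the measures $\hE[Y_k^+\one_{I_k};\omega^k\in\cdot\,]$ on the compact space $[-\infty,\infty]^{\Z^4}$. It increases with $L$.

As $R\to\infty$ we have $\hE[U_{n-k}^+;J_k]\to\E D^L_k(0)$. By Lemma \ref{l:chaos}, this limit is bounded in $k$, and its lower limit in $k$ is positive if $L$ is large. Lemma \ref{l:factor} with $H=1$ and Lemma \ref{l:walk}(i) then show that the mass of $\mathbf n_{L,k}$ is bounded in $k$. Fix once and for all a sequence of values of $k$ along which $\mathbf n_{L,k}$ converges weakly, to $\mathbf n_L$ say, for every $L$.

For $f\in C_c^+(\R)$, with $f(\pm\infty)=0$, and for $\theta>0$ define
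\[
c_{L,r}(\theta,f)=c_1\sqrt{\frac2\pi}\int e^{-\gamma t}f(t)\int\exp\Big(-\theta\sum_{|z|\le r}f(t+\omega_z)\Big)\mathbf n_L(\mathrm d\omega)\ud t\,.
\]
This decreases in $r$ and increases in $L$. Put
\[c_L=\lim_{r\to\infty}c_{L,r}\,,\qquad c_\infty=\lim_{L\to\infty}c_L\,,\qquad\Psi(f)=c_0\int_0^1c_\infty(\theta,f)\ud\theta\in[0,\infty]\,.\]
For $s\in\R$ and $s'\in(0,1]$ the definitions give
\begin{equation}\label{e:cov}
\Psi(f(\cdot+s))=e^{\gamma s}\Psi(f)\,,\qquad\Psi(s'f)=c_0\int_0^{s'}c_\infty(\theta,f)\ud\theta\,.
\end{equation}

\emph{Step 2: An identity for subsequential limits.}\\
By Lemma \ref{l:high}(i) and (ii), the pair $(W_R,\Xi_R)$ is tight. Let $(W,\Xi)$ be its limit along a sequence of values of $R$. Passing to a further subsequence in $k$, we may assume that $(W,\Xi,(D^L_k\ud x)_L)$ converges in law to some $(W,\Xi,(\M^L)_L)$. By Lemma \ref{l:chaos}, the measures $\M^L$ have locally finite mean and increase to $c_0\M_\sX$.

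Let $f\in C_c^+(\R^4\times\R)$ be supported in the interior of $K\times[-u+1,u-1]$, and write $f_x=f(x,\cdot)$. Let $\theta>0$, and let $H(W)\in[0,1]$ be a Lipschitz function of finitely many $W(g_i)$ with $g_i\in C_c^\infty$. Define
\[
T_{R,L}=\E\Big[\sum_{x\in\HH^L}f_{x/R}(Y_n(x))\,e^{-\theta\Xi_R(f)}H(W_R)\Big]\,.
\]
We claim that
\begin{equation}\label{e:palm}
\lim_RT_{R,L}=\E\Big[e^{-\theta\Xi(f)}H(W)\int c_L(\theta,f_x)\M^L(\mathrm dx)\Big]\,.
\end{equation}
We prove the upper bound. Below, $o(1)$ denotes terms that vanish as $R\to\infty$, $k\to\infty$, $\eps\to0$ and $r\to\infty$, in this order. Set
\[
f^x(x',t)=f(x',t)\min\big(1,(r|x'-x|-1)^+\big)\,,\qquad f^x_\eps(x',t)=\min_{|s|\le\eps}f^x(x',t+s)\,.
\]
The lower bound is proved in the same way, with a maximum in the definition of $f^x_\eps$.

By Lemma \ref{l:high}(ii) and (iii), at a cost $o(1)$ we may replace $\Xi_R(f)$ in the summand for $x$ by
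\[\sum_{|z|\le r}f_{x/R}(Y_n(x+z))+\Xi_R(f^{x/R})\,.\]
Let $\Xi^x_R$ and $W^x_R$ be computed after setting the noise to zero in the ball of radius $r_{n-k}$ around $x$. We use two events.
\begin{itemize}
\item $\mathcal A_x$: this modification changes each $W_R(g_i)$, and each $X_R(x')$ with $x'\in RK$ and $|x'-x|\ge R/r$, by at most $\eps$.
\item $\mathcal A'_x$: $|Y_n(x+z)-Y_n(x)-\omega^k_z(x)|\le\eps$ for all $|z|\le r$.
\end{itemize}
Translate $x$ to $0$. The contribution of a shell $j\le n-k$ to $X_R(x')$ has a coefficient vector of norm at most $C_re^{2(j-n)}$. Its increments in $x'$ have norm at most $C_r(|x'-x''|/R)^{1/2}$. By chaining, the maximal contribution of this shell to the quantities in $\mathcal A_0$ is sub-Gaussian at scale $C_re^{j-n}$, under both $\PP$ and $\hP$. Likewise, the contribution of a shell $j>k$ to the quantities in $\mathcal A_0'$ is sub-Gaussian at scale $C_re^{-j/2}$.

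If $\mathcal A_0$ fails, one of the former contributions exceeds $c\eps e^{(j-n)/2}$. If $\mathcal A_0'$ fails, one of the latter exceeds $c\eps e^{-j/4}$. By \eqref{e:mto} and Lemma \ref{l:walk}(iii), the expected number of $x\in\HH^L$ for which $\mathcal A_x\cap\mathcal A_x'$ fails is therefore $o(1)$. We also get $\PP(\mathcal A_x^c)=o(1)$.

On $\mathcal A_x$ we have
\begin{equation}\label{e:sand}
\Xi_R(f^{x/R})\ge\Xi^x_R(f^{x/R}_\eps)\ge\Xi_R(f^{x/R}_{2\eps})\,.
\end{equation}
Let $H_x=H(W^x_R)\exp(-\theta\Xi^x_R(f^{x/R}_\eps))$. It depends only on the shells $j>n-k$ around $x$. The first inequality in \eqref{e:sand} gives
\[
T_{R,L}\le\E\Big[\sum_{x\in\HH^L}f_{x/R}(Y_n(x))\exp\Big(-\theta\sum_{|z|\le r}f_{x/R}\big(Y_n(x)+\omega_z^k(x)\big)\Big)H_x\Big]+o(1)\,.
\]
We apply \eqref{e:mto} and Lemma \ref{l:factor} at each $x$, and then Step 1. Writing $\hE_x$ and $J_k(x)$ for the objects centred at $x$, we get
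\[
T_{R,L}\le R^{-4}\sum_xc_{L,r}(\theta,f_{x/R})\,\hE_x\big[H_xU_{n-k}(x);J_k(x)\big]+o(1)\,.
\]

Next we undo the tilt. Define $D^L_{k,R}(x)$ like $D^L_k$, with $U_{n-i}(x)$ in place of $\sU_i$, and with
\[R^{-2}\sum_{|y|\le r_{n-k}}(\bar\kappa*\vartheta_{e^{-k}})(y/R)\,\xi_{x+y}\]
in place of $Z_k$. On the shells $j>n-k$, the density of $\hP_x$ is $e^{4k-\gamma U_{n-k}(x)}$ up to an error that vanishes in $L^2$ as $R\to\infty$. The factor $e^{\gamma Z_k-4v}$ in $D^L_{k,R}(x)$ is independent of those shells and has mean $1+o(1)$. Hence
\[\hE_x[H_xU_{n-k}(x);J_k(x)]=\E[H_xD^L_{k,R}(x)]+o(1)\,.\]
The event $\mathcal A_x$ is also independent of those shells, so $\E[D^L_{k,R}(x);\mathcal A_x^c]\le C_L\PP(\mathcal A_x^c)^{1/2}=o(1)$. The second inequality in \eqref{e:sand} now lets us bound $H_x$ by $H(W_R)\exp(-\theta\Xi_R(f^{x/R}_{2\eps}))$, again at a cost $o(1)$.

For fixed $k$ and $x\in\R^4$, the variable $D^L_{k,R}(\lfloor Rx\rfloor)$ is a function of finitely many linear statistics whose kernels converge in $L^2$. It has bounded moments and converges to $D^L_k(x)$ jointly with $(W_R,\Xi_R)$. Thus
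\[
\limsup_RT_{R,L}\le\E\Big[H(W)\int c_{L,r}(\theta,f_x)\,e^{-\theta\Xi(f^x_{2\eps})}D^L_k(x)\ud x\Big]+o(1)\,.
\]
The integrand in front of $D_k^L$ is bounded and continuous in $x$. By Lemma \ref{l:chaos}(iii) we may let $k\to\infty$, which replaces $D^L_k\ud x$ with $\M^L$. Finally let $\eps\to0$ and $r\to\infty$. Since $\M^L$ has no atoms, $\Xi(f^x)\to\Xi(f)$ for $\M^L$-almost every $x$. Dominated convergence gives \eqref{e:palm}.

\emph{Step 3: The Laplace functional.}\\
Since $se^{-\theta s}\le1/\theta$,
\[\big|T_{R,L}-\E[\Xi_R(f)e^{-\theta\Xi_R(f)}H(W_R)]\big|\le\theta^{-1}\PP(\HH\ne\HH^L)\,.\]
Let $L\to\infty$ in \eqref{e:palm}, using Lemma \ref{l:high}(i) on the left and monotone convergence on the right. As $H$ is arbitrary, the function $\mathcal L(\theta)=\E[e^{-\theta\Xi(f)}\mid W]$ almost surely satisfies, for almost every $\theta>0$,
\[
-\mathcal L'(\theta)=\mathcal L(\theta)\,c_0\int c_\infty(\theta,f_x)\M_\sX(\mathrm dx)\,.
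\]
It is positive and smooth on $(0,\infty)$, and $\mathcal L(0+)=1$. Therefore
\begin{equation}\label{e:laplace}
\E\big[e^{-\Xi(f)}\,\big|\,W\big]=\exp\Big(-\int\Psi(f_x)\M_\sX(\mathrm dx)\Big)\,.
\end{equation}
The functional $\Psi$ does not depend on the chosen sequence of values of $R$. So $(W_R,\Xi_R)$ converges.

\emph{Step 4: The cluster law.}\\
We argue as in \cite{Mai13}. Let $B$ be an open ball. By \eqref{e:cov}, \eqref{e:laplace} and monotone convergence, $\Xi(B\times\cdot)$ has conditional Laplace functional $e^{-\M_\sX(B)\Psi}$. In particular $\Psi$ is finite, and $\Psi(sf)\to0$ as $s\to0$.

Condition on $\M_\sX(B)$ lying in shrinking neighbourhoods of a point $m>0$ in the support of its law. In the limit we find that $e^{-m\Psi}$ is the Laplace functional of a point process on $\R$. Translating this process and using \eqref{e:cov}, we see that the same holds for every $m>0$. So the process is infinitely divisible, and by \cite[Chapter 3]{Kal17}
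\[\Psi(f)=\int(1-e^{-\mu(f)})\,\mathbf N(\mathrm d\mu)\]
for a unique measure $\mathbf N$ on non-zero locally finite point measures.

By uniqueness and \eqref{e:cov}, translations multiply $\mathbf N$ by exponential factors. Hence $\mathbf N(\sup\mu>t)=ae^{-\gamma t}$ for some $a\in[0,\infty]$. Lemma \ref{l:barrier} gives $a<\infty$, and Lemma \ref{l:high}(iv) gives $a>0$. Let $\mathcal D$ be the law of $\mu$ seen from its top point under $\mathbf N(\,\cdot\mid\sup\mu>0)$. By the same translation property, $\mathbf N$ is the image of $a\gamma e^{-\gamma t}\ud t\otimes\mathcal D$ under the map that translates the cluster by $t$. So \eqref{e:laplace} is the Laplace functional of $\CP(a\M_\sX,\mathcal D)$.
\end{proof}

\section{Estimates for the Gibbs measure}\label{s:gibbs}
Replacing $V$ with $V(\sigma\,\cdot)$, we assume $\sigma=1$. Let $\nu$ have density proportional to $e^{-V}$. The vector $\eta=-\Delta_1\psi$ has density proportional to $\prod_ye^{-V(\eta_y)}$ on the subspace $E=\Delta_1(\R^{\Lambda_N})$, and $\varphi_N=\kappa*\eta$.

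Let $G_N$ be the covariance of the Gaussian model, and let $d_N$ be the distance to the boundary of $[0,N]^4$. From \cite[Theorem 1.4 and Section 4]{Sch20} we take
\begin{equation}\label{e:green}
|G_N(v,w)|\le C\log\Big(2+\frac{\max(d_N(v),d_N(w))}{1+|v-w|}\Big)\,,\qquad G_N(\lfloor Nx\rfloor,\lfloor Ny\rfloor)\to G(x,y)\quad(x\ne y)\,.
\end{equation}

\subsection{Comparison with independent noise}
We use two consequences of Pr\'ekopa's theorem, which says that marginals of log-concave functions are log-concave. Let $\mathcal K$ be a symmetric convex set. Its measure under a centred Gaussian law does not increase when $\mathcal K$ is translated. The same is true for the volume of its intersection with a linear subspace.

The first lemma rests on a layer-cake decomposition, as in \cite{BCS26}.

\begin{lemma}\label{l:dom}
Let $E'$ be a subspace of a Euclidean space, with orthogonal projection $\Pi$. If $w$ has density proportional to $\prod_ie^{-V(w_i)}$ on $E'$, then $\E e^{\langle a,w\rangle}\le e^{|\Pi a|^2/2c_V}$ for all $a$.
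\end{lemma}
\begin{proof}
The function $e^{-V(s)+c_Vs^2/2}$ is even and non-increasing in $|s|$, so it is a mixture of indicators of symmetric intervals. Hence the law of $w$ is a mixture of measures $\mu(\,\cdot\mid\mathcal K)$, where $\mu$ is Gaussian on $E'$ with covariance $\Pi/c_V$ and $\mathcal K$ is symmetric and convex. Now
\[\int_{\mathcal K}e^{\langle a,w\rangle}\ud\mu=e^{|\Pi a|^2/2c_V}\mu(\mathcal K-\Pi a/c_V)\le e^{|\Pi a|^2/2c_V}\mu(\mathcal K)\,.\qedhere\]
\end{proof}

In particular $\nu$ satisfies the assumptions of Theorem \ref{t:iid}, and the chaining bound applies to $\eta$. For $E'=E$, the number $|\Pi a|^2$ is the variance of $\langle a,\eta\rangle$ in the Gaussian model.

\begin{lemma}\label{l:dens}
Let $\delta>0$. Let $D\subset\Lambda_N$ be a lattice cube of side $s\ge s_0(\delta)$ at distance at least $\delta s$ from the boundary. The law of $\eta|_D$ has a density of the form $u\mapsto p(Tu)$ with respect to $\nu^{\otimes D}$. Here $p$ is bounded by $C_\delta$ and is $C_\delta$-Lipschitz, and $T$ is a linear map into a Euclidean space with the following properties.
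\begin{enumerate}
\item $T\Delta_1f=0$ whenever $f$ and $\Delta_1f$ are supported in $D$.
\item Let $\Pi_m$ average over a partition of $D$ into $m^4$ nearly equal blocks. In Hilbert--Schmidt norm, $\|T\|\le C_\delta$ and $\|T-T\Pi_m\|\le C_\delta/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: The map $T$.}\\
Let $\chi$ be a smooth cut-off at scale $\delta s$ that equals $1$ within distance $\delta s/3$ of $D$ and vanishes at distance more than $2\delta s/3$. For $u\in\R^D$ define $Tu$ by
\[u+Tu=-\Delta_1\big(\chi\cdot(g*u)\big)\,.\]
Then $u+Tu\in E$, the vector $Tu$ is supported where $\chi$ varies, and (i) holds. By \eqref{e:kappa} and the product rule, the kernel of $T$ satisfies
\[|T(z,y)|\le C_\delta s^{-4}\,,\qquad|T(z,y)-T(z,y')|\le C_\delta s^{-5}|y-y'|\,.\]
This gives (ii).

Each $\eta\in E$ can be written uniquely as $u+Tu+w$, where $u=\eta|_D$ and $w\in E_0=\{w\in E:w|_D=0\}$. So the density of $u$ with respect to $\nu^{\otimes D}$ is proportional to $\mathcal I(Tu)$, where
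\[
\mathcal I(a)=\int_{E_0}q_a(w)\ud w\,,\qquad q_a(w)=\prod_{z\notin D}e^{-V(w_z+a_z)}\,.
\]

\emph{Step 2: Upper bound and regularity.}\\
A product of even functions that are non-increasing in $|s|$ is a mixture of indicators of symmetric boxes. Hence $\mathcal I(a)\le\mathcal I(0)$. The same reasoning applies when one factor is replaced with $e^{-V(s)+c_Vs^2/4}$. Together with Lemma \ref{l:dom} for $E_0$, this gives
\begin{equation}\label{e:onesite}
\int_{E_0}q_a(w)e^{c_V(w_z+a_z)^2/4}\ud w\le\int_{E_0}q_0(w)e^{c_Vw_z^2/4}\ud w\le\sqrt2\,\mathcal I(0)\,.
\end{equation}
The upper bound on $V''$ implies
\begin{equation}\label{e:second}
\tfrac12(q_{a+b}+q_{a-b})\ge\sqrt{q_{a+b}q_{a-b}}\ge q_a\exp\Big(-Ce^{C|b|}\sum_zb_z^2e^{C|w_z+a_z|}\Big)\,.
\end{equation}
Using $e^{-t}\ge1-t$ and \eqref{e:onesite}, we obtain for $|b|\le1$
\[\mathcal I(a+b)+\mathcal I(a-b)-2\mathcal I(a)\ge-C|b|^2\mathcal I(0)\,.\]
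Thus $\mathcal I(a)/\mathcal I(0)+C|a|^2$ is convex, while $\mathcal I/\mathcal I(0)$ takes values in $[0,1]$. Comparing values at distance one along a subgradient shows that $\mathcal I/\mathcal I(0)$ is Lipschitz, with a constant that depends only on $V$.

\emph{Step 3: The normalization.}\\
The function $\mathcal I$ is even. Apply \eqref{e:second} with $a=0$, then Jensen's inequality and \eqref{e:onesite}. This gives $\mathcal I(b)\ge\mathcal I(0)\exp(-C|b|^2e^{C|b|})$. Under $\nu^{\otimes D}$ we have $\E|Tu|^2=\|T\|^2\le C_\delta$, so $\E\,\mathcal I(Tu)\ge c_\delta\mathcal I(0)$. We can therefore take $p=\mathcal I/\E\,\mathcal I(Tu)$.
\end{proof}

By (ii), whenever $u$ has independent centred entries of variance one,
\begin{equation}\label{e:blocks}
\E|p(Tu)-p(T\Pi_mu)|\le C_\delta/m\,.
\end{equation}
Moreover, $p(T\Pi_mu)$ is a uniformly bounded and uniformly Lipschitz function of the $m^4$ normalized block sums of $u$.

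\subsection{Macroscopic averages and the boundary layer}
For uniformly convex $V$, the following auxiliary statement is a version of the result of \cite{Tho23}.

\begin{lemma}\label{l:clt}
$\varphi_N\to\Phi$ in law. Moreover, $\Phi$ is a measurable function of the restriction of $\Delta\Phi$ to $(0,1)^4$.
\end{lemma}
\begin{proof}
Let $f\in C_c^\infty((0,1)^4)$ and $b=\Delta_1(f(\cdot/N))$, so that $|b|^2\to\|\Delta f\|_{L^2}^2$. Choose $D=\Lambda_N\cap N[\delta,1-\delta]^4$ with $\delta$ so small that Lemma \ref{l:dens}(i) gives $Tb=0$. If $u'$ is standard Gaussian noise, then $\langle b,u'\rangle$ is independent of $Tu'$. By \eqref{e:blocks} and the central limit theorem,
\[
\E e^{it\langle b,\eta\rangle}=\E\big[e^{it\langle b,u'\rangle}p(Tu')\big]+o(1)=e^{-t^2|b|^2/2}\,\E p(Tu')+o(1)\,.
\]
Taking $t=0$ shows that $\E p(Tu')\to1$. So $\langle b,\eta\rangle$ converges to $N(0,\|\Delta f\|_{L^2}^2)$.

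Summation by parts gives $-\lambda\langle b,\eta\rangle=\varphi_N(f_N)$, where $f_N\to\Delta^2f$ uniformly. For any $f'\in C_c^\infty((0,1)^4)$, Lemma \ref{l:dom} and \eqref{e:green} yield
\[
\limsup_{N\to\infty}\E\,\varphi_N(f'-f_N)^2\le C\langle f'-\Delta^2f,G(f'-\Delta^2f)\rangle=C\|\Delta(Gf'-f)\|^2_{L^2}\,.
\]
Since $Gf'\in W^{2,2}_0((0,1)^4)$, we can make the right-hand side arbitrarily small by the choice of $f$. So $\varphi_N(f')$ converges to $\Phi(f')$, and joint convergence follows by linearity. The same approximation shows that $\Phi(f')$ is an $L^2$-limit of variables $(\Delta\Phi)(\Delta f)$.
\end{proof}

\begin{lemma}\label{l:bdry}
For every $u\in\R$,
\[\lim_{\delta\to0}\limsup_{N\to\infty}\PP^V_N\Big(\max_{d_N(v)\le\delta N}\varphi_{N,v}>m_N-u\Big)=0\,.\]
\end{lemma}
\begin{proof}
Let $s_1$ be a large constant. By Lemma \ref{l:dom} and \eqref{e:green}, the points with $d_N(v)\le40s_1$ contribute at most $CN^3e^{-c(\log N)^2}$. Cover the remaining points by cubes $Q$ of dyadic side $s\in[s_1,\delta N]$ on which $10s\le d_N\le40s$. There are at most $C(N/s)^3$ cubes of side $s$.

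On $Q$ write $\varphi_N=X_s+h$, where $X_s$ is built from $\eta$ and $h=(\kappa\one_{|\cdot|>s})*\eta$. Lemma \ref{l:dens} for the concentric cube of side $3s$, together with Lemma \ref{l:barrier}, gives
\[\PP^V_N\big(\max_QX_s>m_s+t\big)\le Ce^{-2t}\,.\]
The coefficient vectors of $h(x)$ and $h(x')$ differ by at most $C(|x-x'|/s)^{1/2}$. So the oscillation of $h$ on $Q$ is sub-Gaussian at scale $C$. The average of $X_s$ over $Q$ has a coefficient vector of bounded norm. By \eqref{e:green}, the average of $\varphi_N$ over $Q$ has bounded variance in the Gaussian model. Lemma \ref{l:dom} then shows that $\max_Q|h|$ is sub-Gaussian at scale $C$. Consequently
\[\PP^V_N\big(\max_Q\varphi_N>m_s+t\big)\le Ce^{-3t/2}\,.\]
Since $m_N-m_s\ge\frac52\log(N/s)$, the sum over all cubes is at most $C_u\sum_s(s/N)^{15/4-3}\le C_u\delta^{3/4}$.
\end{proof}

\section{Proof of the main theorems}\label{s:main}
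We keep the normalization $\sigma=1$. Let $a_V$ and $\mathcal D_V$ be given by Theorem \ref{t:iid} for $\nu$.

\begin{proof}[Proof of Theorem \ref{t:ext}]
Fix a closed cube $K\subset(0,1)^4$ at distance more than $2\delta$ from the boundary, and let $R=\delta N$. It suffices to prove convergence over the interior of $K$. We write $\varphi_N=X_R+h_N$, where $X_R$ is built from $\eta$, and we measure positions in units of $N$.

\emph{Step 1: Subsequential limits.}\\
The coefficient vectors of $h_N=(\kappa\one_{|\cdot|>R})*\eta$, restricted to the support of $\eta$, have norm at most $C_\delta$. Their increments have norm at most $C_\delta(|v-v'|/N)^{1/2}$. By Lemma \ref{l:dom} and Kolmogorov's criterion, the interpolated functions $h_N$ are tight in $C(K)$. Let
\[\Xi'_N=\sum_{v\in NK}\delta_{(v/N,\,X_R(v)-m_R)}\,.\]
These processes are tight by Lemma \ref{l:dens} and Theorem \ref{t:iid}.

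By Lemma \ref{l:clt}, along a subsequence $(\varphi_N,h_N,\Xi'_N)\to(\Phi,h,\Xi')$. The rescaled noise $f\mapsto N^{-2}\sum_vf(v/N)\eta_v$ converges jointly to $W'=-\Delta\Phi/\lambda$. Testing $\varphi_N=X_R+h_N$ against smooth functions shows that, in the interior of $K$,
\[\Phi=\sX^\delta+h\,,\qquad\sX^\delta:=(\bar\kappa\one_{|\cdot|\le\delta})*W'\,.\]
In particular $h$ is a function of $\Phi$.

\emph{Step 2: The conditional law of $\Xi'$.}\\
Let $\delta'<\delta$, $O=(\delta',1-\delta')^4$ and $D=\Lambda_N\cap N\overline O$. The process $\Xi'_N$ depends only on $\eta|_D$. Suppose for a moment that this noise has law $\nu^{\otimes D}$. Then Theorem \ref{t:iid} says that, given $W'|_O$, the limit $\Xi'$ has law
\begin{equation}\label{e:cond}
\CP\big(a_V\,\delta^{-8}\M_{\sX^\delta}|_K,\ \mathcal D_V\big)\,.
\end{equation}
The factor $\delta^{-8}$ comes from rescaling $\eps^4\ud x$ in \eqref{e:chaos} from units of $R$ to units of $N$.

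The true law of $\eta|_D$ has the bounded density $p(Tu)$. By \eqref{e:blocks} and the Arzel\`a--Ascoli theorem, along a further subsequence this density converges under $\nu^{\otimes D}$, jointly with the rescaled noise and $\Xi'_N$, to a bounded function of $W'|_O$. Weighting by a function of $W'|_O$ does not change conditional laws given $W'|_O$. So \eqref{e:cond} is also the conditional law for the true limit.

This holds for every $\delta'<\delta$, and the law \eqref{e:cond} does not depend on $\delta'$. Let $\delta'\to0$. By Lemma \ref{l:clt}, the law \eqref{e:cond} is the conditional law of $\Xi'$ given $\Phi$.

\emph{Step 3: Adding the continuous part.}\\
The extremal process of $\varphi_N$ is the image of $\Xi'_N$ under $(x,t)\mapsto(x,t+h_N(x)+m_R-m_N)$, and $m_R-m_N\to\gamma\log\delta$. In the limit, this shift multiplies the Poisson intensity by $e^{\gamma(h+\gamma\log\delta)}=\delta^8e^{\gamma h}$ and leaves the cluster law unchanged. By \eqref{e:shift}, $e^{\gamma h}\M_{\sX^\delta}=\M_\Phi$ in the interior of $K$. So every subsequential limit has conditional law $\CP(a_V\M_\Phi,\mathcal D_V)$ there.
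\end{proof}

\begin{proof}[Proof of Theorem \ref{t:max}]
Let $K_\delta=[\delta,1-\delta]^4$. By Lemmas \ref{l:barrier} and \ref{l:dens} and the tightness of $h_N$, the variable $\max_{NK_\delta}\varphi_N-m_N$ is tight from above. For all but countably many $\delta$ we have $\M_\Phi(\partial K_\delta)=0$ almost surely. For such $\delta$, Theorem \ref{t:ext} gives
\[
\lim_{N\to\infty}\PP^V_N\Big(\max_{NK_\delta}\varphi_N\le m_N+t\Big)=\E\exp\big(-a_V\M_\Phi(K_\delta)e^{-\gamma t}\big)\,.
\]
Let $\delta\to0$ and use Lemma \ref{l:bdry}. With $\mathcal Z=\M_\Phi((0,1)^4)$ we obtain
\[\lim_{N\to\infty}\PP^V_N(\lambda M_N\le m_N+t)=\E\exp\big(-a_V\mathcal Ze^{-\gamma t}\big)\,.\]
We have $\mathcal Z>0$ by Theorem \ref{t:gmc}. The same two estimates show that $\lambda M_N-m_N$ is tight from above, so $\mathcal Z<\infty$.

Now set $t=\lambda x$, and note that $\gamma\lambda=8\pi$ and $m_N/\lambda=\frac1\pi\log N-\frac3{16\pi}\log\log N$. Finally, $V(s)=s^2/2$ satisfies \eqref{e:V}, and changing $a_V$ only translates the limit law.
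\end{proof}

\end{document}
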